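\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dn}[1]{\langle #1\rangle}

\title{Cosine Polynomials with Polylogarithmically Many Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every large $N$ there is a set $A$ of $N$ positive integers for which
\[ f_A(\theta)=\sum_{a\in A}\cos(2\pi a\theta) \]
has at most $(\log N)^C$ zeros in a period, where $C$ is an absolute constant. Littlewood suggested that about $N$ zeros should be unavoidable, and the best published construction has $O((N\log N)^{2/3})$. The main ingredient is a union of long arithmetic progressions whose far endpoints produce oscillations that are almost entirely one-sided, and so create very few zeros.
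\end{abstract}

\section{Introduction}

For a finite set $A$ of non-negative integers, consider the cosine polynomial
\[ f_A(\theta)=\sum_{a\in A}\cos(2\pi a\theta),\qquad \theta\in[0,1). \]
A cosine polynomial with arbitrary non-negative coefficients can have many terms and no real zeros. When every coefficient is $0$ or $1$, some oscillation is forced, and it is natural to ask how much. Let $Z(N)$ be the least number of zeros of $f_A$ in a period over all $A$ with $|A|=N$. Problem~22 of Littlewood's collection \cite{Lit} asks for $Z(N)$, and proposes the answer ``possibly $N-1$, or not much less''.

Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} refuted this by proving $Z(N)=O(N^{5/6}\log N)$. Their sets are obtained from a long interval by deleting a random set of small integers. Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS}, and independently Konyagin \cite{Kon}, brought the number of zeros down to $O((N\log N)^{2/3})$. It is shown in \cite{JS} that this is the best expected number of zeros that the random model can give.

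In the other direction, after work of Borwein and Erd\'elyi \cite{BE}, it was proved by Erd\'elyi \cite{E1} and by Sahasrabudhe \cite{Sah} that $Z(N)\to\infty$. The latter paper gives the bound $(\log\log\log N)^{1/2-o(1)}$. Erd\'elyi \cite{E2} raised the exponent to $1-o(1)$, and Bedert \cite{Bed} then obtained $Z(N)\ge(\log\log N)^{1-o(1)}$. Thus the published upper and lower bounds are two exponentials apart.

\subsection{Main results}

We remove one of these exponentials from above.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every sufficiently large $N$, there is a set of integers $A\subseteq[1,N(\log N)^C]$ with $|A|=N$ for which $f_A$ has at most $(\log N)^C$ zeros in $[0,1)$, counted with multiplicity. In particular $Z(N)\le(\log N)^C$.
\end{theorem}

Equivalently, there are reciprocal polynomials with coefficients $0$ and $1$ that have $2N$ terms and at most $(\log N)^C$ roots on the unit circle. The constant $C$ given by the proof is large, and we have not tried to reduce it.

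The set $A$ has two parts. To describe them, let $T$ be a large integer, put $L=\log T$, and write $\dn{x}$ for the distance from $x$ to the nearest integer. The first part gives a polynomial that is large near every fraction with denominator $q$.

\begin{theorem}\label{thm:near}
There are an odd integer $q$ with $L\le q\le L^{O(1)}$ and a set $A_1\subseteq[1,q^2T]$ with the following properties. The set $A_1$ contains no multiple of $q$, it meets every other residue class in a union of at most two progressions of difference $q$, and
\[ \dn{q\theta}\,|f_{A_1}(\theta)|\ge L^2\qquad\text{whenever}\qquad q^2/T\le\dn{q\theta}\le q^{-2}. \]
\end{theorem}

The second part takes over away from these fractions. Apart from a few very short arcs, it is never comparable in size to the first.

\begin{theorem}\label{thm:far}
Let $L\le P\le L^{O(1)}$. There are a set $A_2\subseteq[1,T]$ and a union $\mathcal E$ of $L^{O(1)}$ arcs, each of length at most $L^{O(1)}/T$, such that every $\theta\notin\mathcal E$ satisfies one of the following:
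\begin{enumerate}
\item $\dn{2\theta}\,|f_{A_2}(\theta)|\ge P$;
\item $\dn{2\theta}\,|f_{A_2}(\theta)|\le L$ and $\dn{2\theta}\le1/P$.
\end{enumerate}
\end{theorem}

\subsection{Periodic coefficients and one-sided oscillation}

This subsection is informal. The structure theorem of \cite{Sah} says that a polynomial with few zeros has piecewise periodic coefficients, so we should look at unions of progressions with a common difference $q$. For such a set, $\sin(\pi q\theta)f_A(\theta)$ is a sum of sines, one for each endpoint of a progression. Endpoints near the origin give a slowly varying function, and the others give a rapidly oscillating one. We would like the slow part to determine the sign. But every long progression has a far end, so the rapid part is at least as large as the slow part in mean square.

Our solution is to move nearly all of the rapid part to the neighbourhoods of a small proportion of the fractions $a/q$, and to make it one-sided there. Near most fractions the slow part then wins. Near almost all of the others the oscillation is very large, but it does not cross zero. One-sidedness comes from a Riesz product whose coefficients are all $0$ or $1$; the usual weights are supplied by Gauss sums in auxiliary variables. The errors in this scheme are small in mean square, and we repair them by adding a few random progressions.

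\subsection{Organization and notes}

Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:lemmas} contains three auxiliary constructions. We prove Theorem~\ref{thm:near} in Section~\ref{sec:near} and Theorem~\ref{thm:far} in Section~\ref{sec:far}; these two sections are independent of each other. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}.

The idea of overpowering the oscillation of a long progression by a polynomial of low degree comes from \cite{BEFL}. Correcting a polynomial where it is small, by a step function with well-chosen signs, is an idea used in the construction of flat Littlewood polynomials \cite{BBMST}. The way in which our Riesz product concentrates near one point is analogous to Kitaev's phase estimation \cite{Kit}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $T$ is sufficiently large and $L=\log T$. We call a quantity \emph{moderate} if it is at most $L^{O(1)}$. We write $e(x)=e^{2\pi ix}$ and $\T=\mathbb R/\Z$, and $\E_x$ denotes an average over a finite set. The supremum norm is $\|\cdot\|$, and $\|\cdot\|_1,\|\cdot\|_2$ are the usual norms on $\T$. We write character groups additively, so that $0$ is the trivial character. A real function $F$ is \emph{$\kappa$-steady} if $\sup|F|\le\kappa\inf|F|$.

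A trigonometric polynomial $F$ of degree at most $n$ satisfies Bernstein's inequalities $\|F'\|\le2\pi n\|F\|$ and $\|F'\|_1\le2\pi n\|F\|_1$. If $\T$ is cut into $k$ equal arcs $I$, then $\max_I|F|\le\int_I(k|F|+|F'|)$, and so
\begin{equation}\label{eq:sample}
\sum_I\max_I|F|\ll(k+n)\|F\|_1 .
\end{equation}

The next lemma follows from the tail bounds of Bernstein and Hoeffding \cite[Chapter 2]{BLM} and a union bound.

\begin{lemma}\label{lem:conc}
Let $X_1,X_2,\dots$ be finitely many independent real random functions on a set of size $T^{O(1)}$. Suppose that $\E X_i(s)=0$, $|X_i(s)|\le\beta$ and $\sum_i\E X_i(s)^2\le v$ for all $s$. Then
\[ \E\max_s\Big|\sum_iX_i(s)\Big|^2\ll Lv+L^2\beta^2 . \]
The last term may be omitted if each $X_i$ is a fixed function times a uniform random sign. \qed
\end{lemma}

We shall also use this when $s$ includes a variable $t\in\T$. In every such case the sum is $T^{O(1)}\beta$-Lipschitz in $t$, so it is enough to pass to a net.

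For an integer $R\ge2$ and a continuous $\varphi\ge0$ on $\T$, put $\cM_R\varphi=\max_\theta\frac1R\sum_{k=0}^{R-1}\varphi(\theta+k/R)$.

\begin{lemma}\label{lem:digits}
We have $\int_\T\prod_{i=0}^{d-1}\varphi_i(R^i\theta)\,d\theta\le\prod_{i=0}^{d-1}\cM_R\varphi_i$.
\end{lemma}
\begin{proof}
The product over $i\ge1$ has period $1/R$, so we may replace $\varphi_0$ by its average over translates by multiples of $1/R$. Bound this by $\cM_R\varphi_0$, substitute for $R\theta$, and use induction.
\end{proof}

\begin{lemma}\label{lem:code}
Let $p$ be prime, let $G$ be a finite vector space over $\F_p$, let $x_0\in G$ be non-zero, and let $d>8\log|G|$. There is a linear map $x\mapsto(x_i)_{0\le i<d}$ from $G$ to $\F_p^d$ that sends the given vector to $(1,\dots,1)$, and sends every non-zero vector to one with at least $d/4$ non-zero coordinates.
\end{lemma}
\begin{proof}
Extend the given vector to a basis, and map the other basis vectors at random. A vector that is not a multiple of the given one has a uniformly distributed image, and so fails with probability at most $e^{-d/8}$.
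\end{proof}

Finally, we recall the evaluation of quadratic Gauss sums. In a field of order $p\equiv1\pmod4$, the non-zero squares and the non-squares are both symmetric sets. The sum of an additive character over either set is one of the three numbers
\begin{equation}\label{eq:gauss}
(p-1)/2,\qquad(-1+\sqrt p)/2,\qquad(-1-\sqrt p)/2 .
\end{equation}

\section{Some Preparatory Lemmas}\label{sec:lemmas}

Our first lemma colours an interval by the elements of $\F_2^r$. One character of the colouring has a Fourier transform that is spread over the whole circle. The transforms of the other characters are concentrated on small and nearly disjoint sets.

\begin{lemma}\label{lem:spread}
Let $V=\F_2^r$, let $*$ be a non-trivial character of $V$, let $K\ge2$ be an integer, and let $\Lambda\ge K|V|$. There are an integer $D$ with $\Lambda^3\le D\le\Lambda^{O(1)}$ and a map $g:\{0,\dots,D-1\}\to V$ such that the polynomials
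\[ U_x(\theta)=\sum_{j=0}^{D-1}x(g(j))\cos(2\pi(2j+1)\theta),\qquad x\in\widehat V, \]
have the following properties.
\begin{enumerate}
\item[(a)] $\|U_*\|\le2K\sqrt D$, and $|U_*|\ge\sqrt D/K^2$ outside a set of measure $O(1/K)$.
\item[(b)] $\|U_x\|_1\le\sqrt D/\Lambda$ for $x\ne*$.
\item[(c)] $\|U_xU_{x'}\|_1\le D/\Lambda$ for $x\ne x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Rudin--Shapiro polynomials \cite{Rud} are $\Psi_m(z)=\sum_{0\le j<2^m}(-1)^{\sum_uj_uj_{u+1}}z^j$, where $j_0,j_1,\dots$ are the binary digits of $j$. From $\Psi_{m+1}(z)=\Psi_m(z^2)+z\Psi_m(-z^2)$ we get
\begin{equation}\label{eq:RS}
|\Psi_m(z)|^2+|\Psi_m(-z)|^2=2^{m+1}\qquad(|z|=1).
\end{equation}
Let $R=2^s$ for a large constant $s$, let $d=\lceil C_1\log\Lambda\rceil$ for a large constant $C_1$, and put $D=2K^2R^d$. Write $j<D$ as $kR^d+j'$ with $0\le j'<R^d$. Let $j_0,\dots,j_{sd-1}$ be the binary digits of $j'$, and let $j_{sd}=0$. For $0\le i<d$ put
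\[ \beta_i(j)=\sum_{si\le u<s(i+1)}j_uj_{u+1}+1_{i=0}\big(\epsilon_k+\lfloor k/2\rfloor j_0\big), \]
where the bits $\epsilon_k$ are to be chosen. Apply Lemma~\ref{lem:code} to $\widehat V$ and $*$, and define $g$ by $x(g(j))=(-1)^{\sum_ix_i\beta_i(j)}$. Then
\[ U_*(\theta)=\sum_{k=0}^{2K^2-1}(-1)^{\epsilon_k}\operatorname{Re}\Big[e\big((2kR^d+1)\theta\big)\Psi_{sd}\big((-1)^{\lfloor k/2\rfloor}e(2\theta)\big)\Big], \]
and the upper bound in (a) follows from \eqref{eq:RS}.

Outside a set of measure $O(1/K)$ we have $|\sin(4\pi R^d\theta)|\ge4/K$. Fix such a $\theta$. By \eqref{eq:RS} and the inequality $|\sin\phi|\le|\cos\alpha|+|\cos(\alpha+\phi)|$, each group of terms $4m\le k<4m+4$ contains one of modulus at least $2R^{d/2}/K\ge\sqrt D/K^2$. Choose the $\epsilon_k$ at random. By the Erd\H{o}s--Littlewood--Offord lemma \cite{Erd}, a randomly signed sum with $m$ terms of modulus at least $\delta$ lies in $(-\delta,\delta)$ with probability $O(m^{-1/2})$. So $|U_*(\theta)|<\sqrt D/K^2$ with probability $O(1/K)$, and some choice of the $\epsilon_k$ gives (a).

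For (b) and (c), split $\sum_jx(g(j))e(j\theta)$ into $2K^22^d$ pieces by fixing $k$ and the digits $j_0,j_s,\dots,j_{s(d-1)}$. Each piece has modulus $\prod_i|\varphi_i(R^i\theta)|$. Here, with $z=e(2\theta)$, the factor $\varphi_i(\theta)$ is $1+z+\dots+z^{R/2-1}$ if $x_i=0$, and is $\Psi_{s-1}(\pm z)$ or $(\Psi_s-\Psi_{s-1})(\pm z)$ if $x_i=1$. By Parseval and Cauchy--Schwarz, all such factors satisfy $\cM_R|\varphi|\le\sqrt R$ and $\cM_R|\varphi\varphi'|\le R$. A factor of the first kind has $\cM_R|\varphi|\ll\log R$, and one of the second kind is $O(\sqrt R)$ everywhere. If $s$ is large enough, we therefore gain a factor $2^{-12}$ in the first bound when $\varphi$ is of the first kind, and in the second bound when $\varphi,\varphi'$ are of different kinds.

If $x\ne*$ then $x_i=0$ for at least $d/4$ indices, and if $x\ne x'$ then $x_i\ne x_i'$ for at least $d/4$ indices. Lemma~\ref{lem:digits} now gives
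\[ \|U_x\|_1\le2K^2\,2^d\,2^{-3d}R^{d/2},\qquad\|U_xU_{x'}\|_1\le4K^4\,4^d\,2^{-3d}R^d, \]
and (b) and (c) follow if $C_1$ is large.
\end{proof}

The same method lets us move functions from $\F_{29}^r$ to a cyclic group while keeping different characters apart.

\begin{lemma}\label{lem:transfer}
Let $\Gamma=\F_{29}^r$ and $\Lambda\ge|\Gamma|$. There are a prime $q$ with $\Lambda\le q\le\Lambda^{O(1)}$, a symmetric set $\Omega\subseteq\Z_q$ with $|\Omega|\ge q/2$, and an odd map $\phi:\Omega\to\Gamma$ with fibres of equal size, such that the real functions
\[ m_\zeta(a)=q^{-1/2}\sum_{j\in\Omega}\overline{\zeta(\phi(j))}\,e(aj/q),\qquad\zeta\in\widehat\Gamma, \]
satisfy $\E_a|m_\zeta(a)m_{\zeta'}(a)|\le1/\Lambda$ for $\zeta\ne\zeta'$.
\end{lemma}
\begin{proof}
Let $d=\lceil C_1\log\Lambda\rceil$ with $C_1$ large, and take a prime $29^d<q<2\cdot29^d$. Let $\Omega$ consist of the numbers $j=\sum_{i<d}j_i29^i$ with $|j_i|\le14$. Apply Lemma~\ref{lem:code} to $\widehat\Gamma$ and define $\phi$ by $\zeta(\phi(j))=e(\sum_i\zeta_ij_i/29)$. This is a surjective linear function of the digits, so it is odd and has equal fibres. With $\Delta(\theta)=\sin(29\pi\theta)/\sin(\pi\theta)$ we have
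\[ \sqrt q\,m_\zeta(a)=\prod_{i<d}\Delta(29^ia/q-\zeta_i/29). \]
By Cauchy--Schwarz, $\cM_{29}|\Delta(\cdot-c/29)\Delta(\cdot-c'/29)|\le29$. If $c\ne c'$ in $\F_{29}$, equality would make $|\Delta(\theta+k/29)|$ independent of $k$ for some $\theta$, and this never happens. So in that case the bound is $29\varrho$ with an absolute $\varrho<1$. By \eqref{eq:sample} and Lemma~\ref{lem:digits}, $\E_a|m_\zeta m_{\zeta'}|\ll\varrho^{d/4}$.
\end{proof}

The last lemma of this section is the source of one-sidedness. It provides products $\Pi_c$ that have constant sign and, in a weighted sense, usually have a single narrow peak. Then $\sin(2\pi t)\Pi_c(t)$ is nearly of constant sign, and adding a small constant makes it exactly so.

\begin{lemma}\label{lem:riesz}
Let $M$ be a large integer. There are $d\ll\log M$, a non-empty symmetric set $H\subseteq\F_{29}^d$, an odd map $y:H\to\Z$ with $|y|\le dM$, and a division of the vectors $c\in\F_{29}^d$ into \emph{good} and \emph{bad}, such that the real quantities
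\[ \Pi_c(t)=\sum_{h\in H}e\Big(\frac{c\cdot h}{29}+y(h)t\Big),\qquad s_c=\frac1i\sum_{h\in H:\,|y(h)|\ge2}y(h)\,e\Big(\frac{c\cdot h}{29}\Big) \]
have the following properties.
\begin{enumerate}
\item[(a)] If $c$ is good, then $\varrho(t)\sin(2\pi t)\Pi_c(t)+M^{-10}s_c$ is $M^{15}$-steady for every $\varrho:\T\to[1,3]$.
\item[(b)] $\E_c\,1_{c\text{ bad}}\big(\|\sin(2\pi t)\Pi_c(t)\|+M^{-10}|s_c|\big)^2\le|H|/M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H_0\subseteq\F_{29}$ consist of $\pm1$ and the $14$ non-squares. Put $y_0(\pm1)=\pm1$, and $y_0=0$ on the non-squares. Let $H=H_0^d$ and $y(h)=\sum_ik_iy_0(h_i)$, where $k_i\in\{1,\dots,M\}$. Then
\[ \Pi_c(t)=\prod_i\big(\gamma_0(c_i)+2\cos2\pi(c_i/29+k_it)\big), \]
where $\gamma_0(c_i)$ is one of the numbers \eqref{eq:gauss} with $p=29$. These all have modulus greater than $2$, so $\Pi_c$ has constant sign. By Parseval,
\begin{equation}\label{eq:cov}
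\E_c\,\Pi_c(t)\Pi_c(t')=|H|\,\psi(t-t'),\qquad\psi(u)=\prod_i\big(1-\tfrac14\sin^2(\pi k_iu)\big).
\end{equation}
If the $k_i$ are independent and uniform and $\dn u\ge1/M$, then $\E\sin^2(\pi k_iu)\ge1/4$, so $\E\psi(u)\le(15/16)^d$. We may therefore fix $d\ll\log M$ and the $k_i$ so that $\int_{\dn u\ge1/M}\psi\le M^{-50}$.

Put $n=dM$. Let $|\Pi_c|$ attain its maximum $\eta_c$ at $t_c$, and let $\eta_c'$ be its maximum over $\dn{t-t_c}\ge2/M$. Call $c$ good if
\[ \eta_c'\le M^{-20}\eta_c\qquad\text{and}\qquad\dn{2t_c}>8/M. \]
By Bernstein's inequality, $|\Pi_c|\ge\eta_c/2$ within $1/(4\pi n)$ of $t_c$, and $|\Pi_c|\ge\eta_c'/2$ within $\eta_c'/(4\pi n\eta_c)$ of the point defining $\eta_c'$. Comparing coefficients, we also have
\begin{equation}\label{eq:sc}
s_c=2\int_\T\sin(2\pi t)\Pi_c(t)\,dt-\frac{\Pi_c'(0)}{2\pi},\qquad\text{and so}\qquad|s_c|\ll n\eta_c .
\end{equation}

Let $c$ be good. On the arc $\dn{t-t_c}\le2/M$ we have $|\sin2\pi t|\ge1/M$, and $\sin(2\pi t)\Pi_c(t)$ has a constant sign $\sigma$. Off this arc, and in particular at $0$, we have $|\Pi_c|\le M^{-20}\eta_c$. As $\Pi_c$ has constant sign, $\Pi_c'(0)^2\le2|\Pi_c(0)|\,\|\Pi_c''\|\ll n^2M^{-20}\eta_c^2$. By \eqref{eq:sc}, $\sigma s_c\gg\eta_c/(nM)$, so $\sigma s_c\ge M^{-3}\eta_c$. Thus $\sigma$ times the function in (a) lies between $(M^{-13}-3M^{-20})\eta_c$ and $4\eta_c$. This proves (a).

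Since $\Pi_c(t)\Pi_c(t')>0$ everywhere, its integral over $\dn{t-t'}\ge1/M$ is $\gg(\eta_c')^2/n^2$. So \eqref{eq:cov} gives $\E_c(\eta_c')^2\ll n^2M^{-50}|H|$. Hence the vectors with $\eta_c'>M^{-20}\eta_c$ contribute $O(n^2M^{-10}|H|)$ to (b). For any other bad $c$, the bracket in (b) is $O(\eta_c/M)$, and $\eta_c^2\ll n\int_{\dn{2t}\le9/M}\Pi_c^2$. By \eqref{eq:cov} these vectors contribute $O(nM^{-3}|H|)$. This proves (b).
\end{proof}

\section{Near the Rationals}\label{sec:near}

In this section we prove Theorem~\ref{thm:near}. A progression will be recorded as an interval attached to its residue class. Until the last step we also allow fractional endpoints at the origin, which we call charges.

A \emph{system} on a finite abelian group assigns to each element $j$ an interval $I(j)$ with integer endpoints, possibly empty, and a \emph{charge} $\mu(j)\in[-1,1]$. We require that $I(-j)=-I(j)$, that $\mu(-j)=-\mu(j)$, and that $I(j)\subseteq(0,\infty)$ whenever $\mu(j)>0$. If $I(j)=[u,v]$, put
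\[ \partial(j;t)=\frac{e(vt)-e(ut)+\mu(j)}{i}, \]
omitting the exponentials if $I(j)$ is empty. Then $|\partial|\le3$, and
\begin{equation}\label{eq:sym}
\partial(-j;t)=\overline{\partial(j;t)},\qquad\partial(-j;-t)=-\partial(j;t).
\end{equation}
In particular the Fourier transform of $\partial$ in the variable $j$ is real. To \emph{stretch} by a positive integer $\kappa$ is to replace $I(j)$ by $\kappa I(j)$ and keep the charge. This replaces $t$ by $\kappa t$.

\subsection{The basic system}

Let $B$ be a power of $2$ with $L^{100}\le B<2L^{100}$. Apply Lemma~\ref{lem:riesz} with $M=B^8$, and put $n=dM+1$. Let $p$ be the least power of $29$ with $p\ge25B^{16}$, and set
\[ \Gamma=\F_p\times\F_{29}^d,\qquad\rho=|H|/|\Gamma|. \]
Let $V_0$ be a vector space over $\F_2$ of size $B^9$. By Hoeffding's inequality, a random map $\iota:V_0\to\{0,\dots,B-1\}$ satisfies, with positive probability,
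\[ \big|\E_v\,x(v)\big(1_{\iota(v)=b}-1/B\big)\big|\le B^{-3}\qquad\text{for all }x\in\widehat{V_0}\text{ and }0\le b<B. \]
Fix such a map and put $\Theta_x(t)=\E_v\,x(v)e(2\iota(v)t)$. Since $\Theta_x(0)=0$ for $x\neq0$, and $|e(2bt)-1|\le2b|\sin2\pi t|$, we have
\begin{equation}\label{eq:theta}
\|\Theta_0\|_2^2\le4/B,\qquad|\Theta_x(t)|\le B^{-1}|\sin2\pi t|\quad(x\ne0).
\end{equation}

The \emph{basic system} lives on $V_0\times\Gamma$. For $v\in V_0$, $h\in H$ and non-squares $l\in\F_p$, its intervals are
\begin{gather*}
I(v,1,h)=[0,\ y(h)+n+2\iota(v)],\qquad I(v,-1,h)=[y(h)-n-2\iota(v),\ 0],\\
I(0,l,h)=[y(h)-1,\ y(h)+1].
\end{gather*}
We put $\mu(0,l,h)=M^{-10}y(h)$ when $|y(h)|\ge2$. All other intervals are empty and all other charges vanish. Write $\widehat\partial(x,\zeta;t)=\E_{v,z}\,x(v)\zeta(z)\partial(v,z;t)$, where $z$ runs over $\Gamma$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
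\item[(a)] The sum of $\|\widehat\partial(x,\zeta;\cdot)\|^2$ over those pairs with $x\ne0$ for which $\widehat\partial(x,\zeta;\cdot)$ is not $M^{15}$-steady is $O(\rho/B)$.
\item[(b)] Write $\E_v\,\partial(v,z;t)=\Sigma(z)+\Xi(z;t)$, where $\Xi$ has mean zero in $t$. Then $\E_z|\Sigma(z)|^2\ge2\rho$ and $\E_z\|\Xi(z;\cdot)\|_2^2\ll\rho/B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\zeta(l,h)=\chi(l)e(c\cdot h/29)$, and let $\gamma(\chi)$ be the sum of $\chi$ over the non-squares. By \eqref{eq:gauss}, $|\gamma(\chi)|\ge2B^8$. For $x\ne0$, the definitions give
\[ |\Gamma|\,\widehat\partial(x,\zeta;t)=\frac{\gamma(\chi)}{B^9}\Big(2\sin(2\pi t)\Pi_c(t)+M^{-10}s_c\Big)+2\Pi_c(t)\operatorname{Im}\big(\chi(1)e(nt)\Theta_x(t)\big). \]
By \eqref{eq:theta}, this is $\gamma(\chi)B^{-9}$ times a function of the form in Lemma~\ref{lem:riesz}(a). So only bad $c$ contribute to the sum in (a). As $\sum_\chi\gamma(\chi)^2\le p^2$, Lemma~\ref{lem:riesz}(b) bounds that sum by
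\[ B^9\cdot\frac{p^2}{B^{18}|\Gamma|^2}\cdot29^d\cdot\frac{9|H|}M=\frac{9p\rho}{B^9M}\ll\frac\rho B . \]

For (b), if $z=(\pm1,h)$ with $h\in H$, then $|\Sigma(z)|=1$ and $|\Xi(z;t)|=|\Theta_0(t)|$. At the other points of $\F_p\times H$ we have $|\Xi|\ll B^{-9}$, and elsewhere $\Xi=0$. Hence $\E_z\|\Xi\|_2^2\ll\rho/B+p\rho B^{-18}\ll\rho/B$.
\end{proof}

\subsection{Passing to a cyclic group}

Choose a prime $\ell\equiv1\pmod4$ with $\ell\rho\asymp\sqrt B$. Since $\rho\le1/p$, we have $\ell>B^9$. Let $\mathcal Q$ be the set of non-zero squares modulo $\ell$, represented in $(-\ell/2,\ell/2)$, and put $\gamma_\ell(b)=\sum_{k\in\mathcal Q}e(bk/\ell)$. This function takes three values, each of modulus at least $\sqrt\ell/3$.

We shall use one copy of the basic system for each $k\in\mathcal Q$, and we separate the copies in two ways. First, let $n'=2n+2B$, which bounds the endpoints in the basic system, and put $\kappa_k=n'\ell+|k|$. Then
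\begin{equation}\label{eq:kappa}
m\kappa_k\ne m'\kappa_{k'}\qquad\text{if }0<|m|,|m'|\le n'\text{ and }k'\ne\pm k .
\end{equation}
Second, let $\mathbb K$ be a field of characteristic $2$ with $\ell\le|\mathbb K|<2\ell$. Put $V=\F_2\times\mathbb K^2$ and $*(v_0,v_1,v_2)=(-1)^{v_0}$. Fix an $\F_2$-linear surjection $\pi:\mathbb K\to V_0$ and elements $\lambda_k\in\mathbb K$ with $\lambda_k=\lambda_{k'}$ exactly when $k'=\pm k$. Define $\pi_k:V\to V_0$ by $\pi_k(v)=\pi(v_1+\lambda_kv_2)$. If $k'\ne\pm k$ then $(\pi_k,\pi_{k'})$ maps onto $V_0^2$, so no non-trivial character of $V$ factors through both maps.

Let $X$ be a moderate number exceeding $|V||\Gamma|$, $\ell M^{15}$ and $2(n')^2\ell$. We choose three more primes.
\begin{itemize}
\item Apply Lemma~\ref{lem:transfer} to $\Gamma$ with $\Lambda=X^{20}$. This gives a prime $q_2$, and $\Omega$, $\phi$, $m_\zeta$.
\item Let $q_0=2J+1$ be a prime with $J\asymp q_2^3$.
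\item Apply Lemma~\ref{lem:spread} to $V$ with $K=2$ and $\Lambda=J^{10}$. This gives $D$, $g$, $U_x$. Let $q_1$ be a prime with $2D<q_1\le2D+D^{2/3}$, which exists by Ingham's theorem \cite{Ing}.
\end{itemize}
The primes $\ell<q_2<q_0<q_1$ are all moderate.

The \emph{block} is the following system on $\Z_\ell\times\Z_{q_1}\times\Z_{q_2}$. Suppose that $k\in\mathcal Q$, $0\le j<D$, $*(g(j))=1$ and $j_2\in\Omega$. At the two points $(k,\pm(2j+1),j_2)$ we place the interval and charge that the basic system has at $(\pi_k(g(j)),\phi(j_2))$, stretched by $\kappa_k$. We place nothing elsewhere. The $2D$ residues $\pm(2j+1)$ are distinct modulo $q_1$, so this is well defined. For $\ba=(a_1,a_2)\in\Z_{q_1}\times\Z_{q_2}$ and $b\in\Z_\ell$, the normalized transform of the block is
\[ \cC(\ba;b,t)=(q_1q_2)^{-1/2}\sum_{k,j_1,j_2}e\Big(\frac{bk}\ell+\frac{a_1j_1}{q_1}+\frac{a_2j_2}{q_2}\Big)\partial(k,j_1,j_2;t). \]
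We regard $\cC(\ba)$ as a function of $(b,t)$; its supremum norm and steadiness refer to both variables. It has degree at most $X$ in $t$ and is even in $b$. So \eqref{eq:sym} gives
\begin{equation}\label{eq:odd}
\cC(-\ba;b,-t)=-\cC(\ba;b,t).
\end{equation}

Put $u_x(a_1)=2q_1^{-1/2}U_x(a_1/q_1)$. Fourier inversion on $V_0\times\Gamma$ gives
\begin{equation}\label{eq:expand}
\cC(\ba;b,t)=\sum_{x\in\widehat V}\sum_{\zeta\in\widehat\Gamma}u_x(a_1)m_\zeta(a_2)F_{x,\zeta}(b,t),
\end{equation}
where
\[ F_{0,\zeta}=F_{*,\zeta}=\frac12\sum_{k\in\mathcal Q}e(bk/\ell)\,\widehat\partial(0,\zeta;\kappa_kt),\qquad F_{x,\zeta}=\cos(2\pi bk/\ell)\,\widehat\partial(x',\zeta;\kappa_kt). \]
The second formula applies when $x$ or $x+*$ equals $x'\circ\pi_k$ with $x'\ne0$, a condition that determines $x'$ and $\pm k$. All other $F_{x,\zeta}$ vanish. There are at most $X$ terms in \eqref{eq:expand}, and $\|F_{x,\zeta}\|\le X$.

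By Parseval, $\E\,m_\zeta^2\le1$ and $\E\,u_x^2=2D/q_1\le1$. In particular $\E_\ba\|\cC(\ba)\|^2\le X^4$. Lemma~\ref{lem:spread} and \eqref{eq:sample} give
\begin{equation}\label{eq:u}
\|u_*\|\ll1,\qquad\E|u_x|\ll J^{-10}\quad(x\ne*),\qquad\E|u_xu_{x'}|\ll J^{-10}\quad(x\ne x').
\end{equation}
Let $\mathcal S$ be the set of $a_1\ne0$ such that $|u_x(a_1)|\ge J^{-5}$ for some $x\ne*$. By \eqref{eq:u},
\begin{equation}\label{eq:sparse}
|\mathcal S|\ll XJ^{-5}q_1 .
\end{equation}
Call $\ba$ a \emph{peak} if $a_1\in\mathcal S$ and $\cC(\ba)$ is $3X$-steady. By \eqref{eq:odd}, the peaks form a symmetric set. We now show that, away from the peaks, $\cC$ is close in mean square to a function that does not depend on $t$.

\begin{lemma}\label{lem:block}
We can write $\cC(\ba;b,t)=\gamma_\ell(b)S(\ba)+\cN(\ba;b,t)+E(\ba;b,t)$, where:
\begin{enumerate}
\item[(a)] $S$ is real and odd, $|S(\ba)|\ll\sqrt{q_2}$ if $a_1\ne0$, and the mean of $S^2$ over $a_1\ne0$, $a_2\ne0$ is $\gg\rho$;
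\item[(b)] $\|\cN(\ba)\|^2\ll\ell^2q_2(1+q_11_{a_1=0})$ and $\E_\ba\max_b\|\cN(\ba;b,\cdot)\|_2^2\ll B^{-1/2}$;
\item[(c)] $\E_\ba\,1_{\ba\text{ not a peak}}\,\|E(\ba)\|^2\ll B^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\bar u(a_1)=\frac12\big(u_*(a_1)+u_0(0)1_{a_1=0}\big)$, and let
\[ \widetilde\Sigma(a_2)=q_2^{-1/2}\sum_{j\in\Omega}e(a_2j/q_2)\Sigma(\phi(j)). \]
Define $\widetilde\Xi(a_2;t)$ from $\Xi$ in the same way, and set
\[ S=\bar u(a_1)\widetilde\Sigma(a_2),\qquad\cN=\bar u(a_1)\sum_{k\in\mathcal Q}e(bk/\ell)\,\widetilde\Xi(a_2;\kappa_kt). \]
The pointwise bounds in (a) and (b) are immediate. The function $\bar u$ is even, has mean square at most $1$, and has mean square $\gg1$ over $a_1\ne0$. By \eqref{eq:sym}, $\widetilde\Sigma$ is real and odd. Since $\phi$ has equal fibres, Parseval and Lemma~\ref{lem:basic}(b) give $\E\,\widetilde\Sigma^2\ge\rho$ and $\E\|\widetilde\Xi\|_2^2\ll\rho/B$. This proves (a). By \eqref{eq:kappa}, the terms of $\cN$ belonging to different pairs $\pm k$ are orthogonal in $t$. So $\|\cN\|_2^2\le\ell\,\bar u^2\|\widetilde\Xi\|_2^2$ for every $b$, and (b) follows from $\ell\rho\asymp\sqrt B$.

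The remainder is $E=E_0+E_1$. Here $E_0$ is $1_{a_1\ne0}$ times the sum of the terms of \eqref{eq:expand} with $x=0$, and $E_1$ is the sum of the terms with $x\notin\{0,*\}$. We have
\[ \E\,u_0^21_{a_1\ne0}=\frac{2D}{q_1}\Big(1-\frac{2D}{q_1}\Big)\le D^{-1/3}\le J^{-10}, \]
so $\E_\ba\|E_0\|^2\le X^4J^{-10}$.

To treat $E_1$, write $\omega=(x,\zeta)$ and $r_\omega=|u_x(a_1)m_\zeta(a_2)|$. For each $\ba$ choose a \emph{leading} index $\omega$ that maximizes $r_\omega$. When $a_1=0$ we can and do choose it with $x=0$. Let $\delta(\ba)$ be $X$ times the sum of the other $r_\omega$; this bounds the total size of the non-leading terms. By \eqref{eq:u} and Lemma~\ref{lem:transfer},
\[ \E_\ba\,\delta^2\le X^3\sum_{\omega\ne\omega'}\E_\ba\,r_\omega r_{\omega'}\ll X^{-15}. \]
It remains to bound the norm $\tau=r_\omega\|F_\omega\|$ of the leading term, when this term belongs to $E_1$ and $\ba$ is not a peak. In this situation $a_1\ne0$, and there are three cases.

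If $a_1\notin\mathcal S$, then $\tau\le XJ^{-5}\sqrt{q_2}$. If $a_1\in\mathcal S$ and $F_\omega$ is $X$-steady, then $\tau\le2X\delta$. Indeed, otherwise $|\cC(\ba)|$ would lie between $\tau/(2X)$ and $3\tau/2$, and $\ba$ would be a peak. In the remaining case $F_\omega$ is not $X$-steady. As $|\cos(2\pi bk/\ell)|\ge1/\ell$, the corresponding $\widehat\partial(x',\zeta;\cdot)$ is not $M^{15}$-steady. Since $\E\,r_\omega^2\le1$, Lemma~\ref{lem:basic}(a) shows that this case contributes $O(\ell\rho/B)=O(B^{-1/2})$ to the mean of $\tau^2$. This proves (c).
\end{proof}

\subsection{Random copies of the block}

Put $q'=q_0q_1q_2$ and $q=\ell q'$, and let $\cT=\{t:q^2/T\le|t|\le q^{-2}\}$. If $\xi$ is uniform on $\{1,\dots,T\}$ and $t\in\cT$, then $|\E\,e(k\xi t)|\le1/(2q^2)$ for $1\le|k|\le2X$. Hence every trigonometric polynomial $F$ of degree at most $2X$ satisfies
\begin{equation}\label{eq:equi}
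\Big|\E\,F(\xi t)-\int_\T F\Big|\le\|F\|/J\qquad(t\in\cT).
\end{equation}

For $1\le m\le J$, choose a unit $\alpha_m$ of the ring $\Z_{q_1}\times\Z_{q_2}$ and an integer $\xi_m\in\{1,\dots,T\}$, all uniformly and independently. We define a system on $\Z_\ell\times\Z_{q_0}\times\Z_{q_1}\times\Z_{q_2}$. On each of the slices $j_0=\pm m$ we put a copy of the block, with the coordinates $(j_1,j_2)$ multiplied by $\alpha_m$, and stretched by $\xi_m$. For $a=(a_0,\ba)$, the transform of this system, divided by $\sqrt{q'}$, is
\begin{equation}\label{eq:W}
W(a;b,t)=\sum_{m=1}^Jc_m\,\cC(\alpha_m\ba;b,\xi_mt),\qquad c_m=2q_0^{-1/2}\cos(2\pi a_0m/q_0).
\end{equation}
Note that $c_m^2\le2/J$ and $\sum_mc_m^2\ge1/2$.

For $a\ne0$, let $w(a)$ be the least $w\ge0$ such that
\[ \big|\,|W(a;b,t)|-w\,\big|\ge1\qquad\text{for all }b\in\Z_\ell,\ t\in\cT. \]
Thus adding either $w(a)$ or $-w(a)$ to $W(a;\cdot,\cdot)$ keeps it away from zero. Let $w(0)$ be $1$ plus the maximum of $|W(0;b,t)|$ over the same range. By \eqref{eq:odd}, $w(-a)=w(a)$.

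\begin{lemma}\label{lem:weights}
The $\alpha_m$ and $\xi_m$ can be chosen so that $\E_a\,w(a)^2\le L^{-24}$.
\end{lemma}
\begin{proof}
We show that the mean of $w(a)^2$ over $a$ and the random choices is $O(B^{-1/4})$.

Suppose first that $\alpha_m\ba$ is a peak for some $m$, and put $Y_m=\sum_{m'\ne m}|c_{m'}|\,\|\cC(\alpha_{m'}\ba)\|$. The $m$th term of \eqref{eq:W} is $3X$-steady. Either its modulus is always at least $Y_m+1$, and then $w(a)=0$, or its modulus is always at most $3X(Y_m+1)$. In both cases $w(a)\ll X(Y_m+1)$. For fixed $a$ and $m$, the event that $\alpha_m\ba$ is a peak has probability $O(XJ^{-5})$ by \eqref{eq:sparse}, and is independent of $Y_m$. The mean of $Y_m^2$ is at most $2JX^4$. Summing over $m$, this case contributes $O(X^7J^{-3})$.

To treat the other case, let $G(\ba)=\cC(\ba)-\gamma_\ell S(\ba)$ if $\ba$ is not a peak, and $G(\ba)=0$ if it is. Put
\[ \Sigma_a=\sum_mc_mS(\alpha_m\ba),\qquad Y=\max_{b,\ t\in\cT}\Big|\sum_mc_mG(\alpha_m\ba;b,\xi_mt)\Big|. \]
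If no $\alpha_m\ba$ is a peak, then $W(a;b,t)$ is within $Y$ of $\gamma_\ell(b)\Sigma_a$. One of the numbers $2i(Y+1)$, $0\le i\le3$, is at distance at least $Y+1$ from all three values of $|\gamma_\ell(b)\Sigma_a|$. Hence $w(a)\le6(Y+1)$. This also holds for $a=0$, where $\Sigma_a=0$. Moreover $w(a)=0$ if $Y\le1$ and $|\Sigma_a|\ge6/\sqrt\ell$. So in this case
\begin{equation}\label{eq:w}
w(a)^2\ll Y^2+1_{|\Sigma_a|<6/\sqrt\ell}\,.
\end{equation}
We bound the mean of the right side without conditioning on the absence of peaks.

If $a_1\ne0$ and $a_2\ne0$, Lemma~\ref{lem:block}(a) shows that $\Sigma_a$ is a sum of independent symmetric terms of size $O(\sqrt{q_2/J})$, with total variance $\gg\rho$. By the Berry--Esseen theorem,
\[ \mathbb P\big(|\Sigma_a|<6/\sqrt\ell\,\big)\ll(\ell\rho)^{-1/2}+\big(q_2/(J\rho)\big)^{1/2}\ll B^{-1/4}. \]
The remaining $a$ form a proportion at most $2/q_2$.

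For $Y$, fix $a$ and condition on the unordered pairs $\{\alpha_m,-\alpha_m\}$. The function $G$ satisfies \eqref{eq:odd}. So this conditioning determines
\[ \beta=\max_m|c_m|\,\|G(\alpha_m\ba)\|\qquad\text{and}\qquad v=\sum_mc_m^2\max_b\|G(\alpha_m\ba;b,\cdot)\|_2^2, \]
while $\int_\T G(\alpha_m\ba;b,\cdot)$ has conditional mean zero. By \eqref{eq:equi}, the terms in the definition of $Y$ have means at most $\beta/J$ in modulus, and their second moments sum to at most $v+\beta^2$. Lemma~\ref{lem:conc} gives $\E\,Y^2\ll Lv+L^2\beta^2$. By Lemma~\ref{lem:block}(b,c), the mean of $v$ over $a$ is $O(B^{-1/2})$. The same is true of $\beta^2$, because
\[ \beta^2\ll\frac1J\Big(\ell^2q_2(1+q_11_{a_1=0})+\sum_m1_{\alpha_m\ba\text{ not a peak}}\,\|E(\alpha_m\ba)\|^2\Big). \]
So the right side of \eqref{eq:w} has mean $O(L^2B^{-1/2}+B^{-1/4})=O(B^{-1/4})$.
\end{proof}

It is important that $w(a)$ does not depend on $b$. This lets us make the correction on the single slice $k=0$, which is still empty, and so keeps the rounding error small.

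\begin{proof}[Proof of Theorem~\ref{thm:near}]
Fix a system as in Lemma~\ref{lem:weights}. Identify $\Z_{q_0}\times\Z_{q_1}\times\Z_{q_2}$ and its dual with $\Z_{q'}$, so that the pairing is $e(aj/q')$. For $a\ne0$ choose signs with $\sigma(-a)=-\sigma(a)$, and give the point $(0,j)\in\Z_\ell\times\Z_{q'}$ the charge
\[ \mu(0,j)=(q')^{-1/2}\sum_{a\ne0}\sigma(a)w(a)\sin(2\pi aj/q'). \]
By Lemma~\ref{lem:conc} we can choose the signs so that all these charges have modulus at most $L^{-11}$. They add $\sigma(a)w(a)$ to $W(a;b,t)$ for $a\ne0$, and nothing for $a=0$. So now $|W|\ge1$ for $a\ne0$ and $t\in\cT$.

We next delete all the charges and add random intervals. This is done independently for each pair of opposite non-zero points of $\Z_\ell\times\Z_{q'}$, the two points receiving opposite intervals.
\begin{enumerate}
\item At a point with charge $\mu>0$, add $[-\xi,0]$ with probability $\mu$, where $\xi$ is uniform on $\{1,\dots,T\}$. By the definition of a system, this is disjoint from any interval already there.
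\item At a point $(0,j)$ with $j\ne0$, add $[-\xi,\xi]$ with probability $\delta=Lw(0)/\sqrt{q'}\le L^{-11}$. Here $\mathbb P(\xi=u)$ is proportional to $1/u$ for $1\le u\le T$. We take this event to be disjoint from the one in the first rule.
\end{enumerate}
Let $t\in\cT$. In expectation, the first rule replaces a term $\mu/i$ by $\mu/i+O(q^{-2})$, and so changes $W$ by $o(1)$. The second rule adds, in expectation,
\[ 2\delta\,\E\sin(2\pi\xi t)\cdot\frac{q'1_{a=0}-1}{\sqrt{q'}} . \]
For $a\ne0$ this is $o(1)$. Since $|\sum_{u\le T}\sin(2\pi ut)/u|=\pi/2+o(1)$ on $\cT$, we have $|\E\sin(2\pi\xi t)|\ge1/L$, so for $a=0$ it has modulus at least $w(0)$. Thus the expected value of the new transform has modulus at least $1-o(1)$ for all $a$, $b$ and $t\in\cT$.

The copies of the block have at most $q'\ell p\rho$ charged points, each with charge at most $M^{-8}$ in modulus. So the expected number of added intervals is $O(q'L^{-11})$. By Lemma~\ref{lem:conc}, for some outcome the normalized transform is uniformly within $O(L^{-5}+L/\sqrt{q'})=o(1)$ of its expectation.

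Identifying the whole group with $\Z_q$, we now have families $\mathcal I_j$ of at most two disjoint intervals, with $\mathcal I_{-j}=-\mathcal I_j$ and $\mathcal I_0$ empty, such that
\begin{equation}\label{eq:final}
\Big|\sum_{j=1}^{q-1}e(aj/q)\sum_{[u,v]\in\mathcal I_j}\big(e(vt)-e(ut)\big)\Big|\ge\tfrac12\sqrt{q'}\qquad(a\in\Z,\ t\in\cT).
\end{equation}
The integers $j+qm$ with $1\le j<q$, $[u,v]\in\mathcal I_j$ and $u\le m<v$ form a symmetric set. Let $A_1$ be its positive part. All endpoints are at most $XT$ in modulus, so $A_1\subseteq[1,q^2T]$. For $\theta=(a+t)/q$ we have
\[ 2\big(e(t)-1\big)f_{A_1}(\theta)=\sum_{j=1}^{q-1}e(aj/q)\,e(jt/q)\sum_{[u,v]\in\mathcal I_j}\big(e(vt)-e(ut)\big). \]
If $t\in\cT$, dropping the factors $e(jt/q)$ changes the right side by $O(q|t|)=o(1)$. So \eqref{eq:final} gives $|t|\,|f_{A_1}(\theta)|\gg\sqrt{q'}$, which is much larger than $L^2$.
\end{proof}

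\section{Away from the Rationals}\label{sec:far}

In this section we prove Theorem~\ref{thm:far}; the notation of Section~\ref{sec:near} is no longer in force. We first build a polynomial of moderate degree that is large outside a small and simply described set. We then correct it on that set by step functions, and imitate the correction with a sparse random set of frequencies. For this the correction must have small non-negative Fourier coefficients, which the following lemma arranges.

\begin{lemma}\label{lem:signs}
Let $\mathfrak m\ge1$. Let $w\ge0$ be an even step function on $\T$, taking the values $w_I$ on the intervals $I$ of a partition of $[0,1/2]$. Suppose that
\[ \int_\T w^2\le\mathfrak m\qquad\text{and}\qquad\sum_Iw_I^2\le\mathfrak m^2. \]
Put $\lambda=1/(L^4\mathfrak m)$ and $\cV(\theta)=L^3\mathfrak m\max(0,\log(\lambda/\dn\theta))$. There is an even step function $\delta$ with $|\delta|=w$, having at most $1/\lambda$ additional steps in $[0,1/2]$, such that $F=\delta+\cV$ satisfies
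\[ 0\le\widehat F(k)\ll1/L\quad(0\le k\le T),\qquad\sum_{k=1}^T\widehat F(k)\ll L^4\mathfrak m . \]
If $[0,\lambda]$ lies in one of the intervals $I$, we may take $\delta=w$ there.
\end{lemma}
\begin{proof}
Refine the partition by the multiples of $\lambda$. After this $\sum_Iw_I^2\le\mathfrak m/\lambda+2\mathfrak m^2\ll L^4\mathfrak m^2$. Give each interval a random sign. An interval contributes $O(w_I\min(\lambda,1/k))$ to $\widehat\delta(k)$. So by Lemma~\ref{lem:conc}, for some choice of signs,
\[ |\widehat\delta(k)|\ll L^{5/2}\mathfrak m\min(\lambda,1/k)\qquad(0\le k\le T). \]
We may reverse all the signs, which gives the last assertion. Integration by parts gives
\[ \widehat\cV(k)=\frac{L^3\mathfrak m}{\pi k}\int_0^{2\pi k\lambda}\frac{\sin u}u\,du\asymp L^3\mathfrak m\min(\lambda,1/k), \]
and $\widehat\cV(0)=2/L$. The lemma follows.
\end{proof}

Note that $\cV$ vanishes for $\dn\theta\ge\lambda$, and that $0\le\cV(\theta)\le1/\dn\theta$.

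\begin{proof}[Proof of Theorem~\ref{thm:far}]
Put $K=\lceil P^{20}\rceil$ and $n=K^{38}$. Let $V$ be a vector space over $\F_2$ with $n\le|V|<2n$, let $*$ be a non-trivial character, and apply Lemma~\ref{lem:spread} with this $K$ and with $\Lambda=K^{200}$.

\medskip\noindent\emph{The polynomial of moderate degree.}
Let $Q\asymp K^{24}$ be a power of $2$. Consider the even step function that equals $\pm K^{12}$ on each arc $[k/Q,(k+1)/Q]$, with Rudin--Shapiro signs on $[0,1/2]$. By \eqref{eq:RS} its Fourier coefficients are $O(K^{12}/\sqrt Q)$, and we take $Q/K^{24}$ large enough that they lie in $[-1/2,1/2]$. Let $\Phi$ be its Fej\'er mean of degree $n$.

For $|k|\le n$ choose sets $S_k=S_{-k}\subseteq V$ of size $|V|/2$, with $\E_v1_{S_k}(v)\,{*}(v)$ within $2/|V|$ of $\widehat\Phi(k)$. Put
\[ \Phi_x(y)=\sum_{|k|\le n}\big(\E_v1_{S_k}(v)x(v)\big)e(ky),\qquad x\in\widehat V. \]
Then $\Phi_*=\Phi+O(1)$. The Fej\'er kernel has mass $O(1/K)$ outside $\dn y\le K^{-13}/Q$, and so
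\begin{equation}\label{eq:Phi}
\|\Phi_*\|\le2K^{12},\qquad|\Phi_*(y)|\ge K^{12}/2\quad\text{if }\dn{Qy}\ge K^{-13}.
\end{equation}
The odd integers $4Dk\pm(2j+1)$ with $|k|\le n$ and $g(j)\in S_k$ are distinct and form a symmetric set. Let $A_0$ be its positive part. Then
\[ f_0(\theta):=f_{A_0}(\theta)=\sum_{x\in\widehat V}U_x(\theta)\Phi_x(4D\theta). \]
Set
\[ h=K^{10}\sqrt D/10,\qquad Y=4DQ\asymp K^4h^2,\qquad\tau=K^6/h^2 . \]
Here $h\ge K^{300}$, and $f_0$ has degree $O(K^{14}Y)$.

We call the arcs $[k/Y,(k+1)/Y]$ \emph{cells}. A cell is \emph{rough} if $|f_0(\theta)-U_*(\theta)\Phi_*(4D\theta)|>h$ somewhere on it. By \eqref{eq:sample} and Lemma~\ref{lem:spread}(b), the number of rough cells is
\begin{equation}\label{eq:rough}
O\big(K^{14}Y\cdot|V|\,n\sqrt D/(\Lambda h)\big)\le K^{-100}Y .
\end{equation}
We also have
\begin{equation}\label{eq:origin}
|f_0(\theta)|\le1/\dn{2\theta}\qquad\text{if }\dn{2\theta}\le1/(10D).
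\end{equation}
Indeed, in this range $|U_0|\ge D/2$, while $\|U_xU_0\|\ll D^2/\Lambda$ for $x\ne0$ by \eqref{eq:sample} and Lemma~\ref{lem:spread}(c). So the terms with $x\ne0$ contribute at most $D$ in total. As $|S_k|=|V|/2$, the term with $x=0$ is $\sin(4\pi D(2n+1)\theta)/(4\sin2\pi\theta)$, and \eqref{eq:origin} follows.

\medskip\noindent\emph{The first correction.}
Apply Lemma~\ref{lem:signs} to the function $100K^3h\,1_{\dn y\le K^{-13}}$, with $\mathfrak m_1=20000K^{-7}h^2$ and with the positive sign near $0$. We obtain $F_1=\delta_1+\cV_1$ such that
\begin{equation}\label{eq:F1}
|F_1(y)|\ge100K^3h\ \text{ if }\dn y<K^{-13},\qquad F_1(y)=0\ \text{ if }\dn y>K^{-13}.
\end{equation}
If $\dn y\ge1/T$ then $|F_1(y)|\ll L^4\mathfrak m_1$, and so $|F_1(y)|\le1/\tau$.

\medskip\noindent\emph{The second correction.}
For a cell $I$, let $\eta_I=\min_I\dn{2\theta}$. Call $I$ \emph{central} if $\eta_I<\tau$. For the other cells put $h_I=\max(h,P/\eta_I)$. Since $\tau Y\asymp K^{10}$, we have $\dn{2\theta}\le2\tau$ on the central cells.

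\begin{claim}\label{claim:w}
There is an even step function $w\ge0$ of period $1/2$, with moderately many steps, that vanishes on the central cells and has the following properties. On every other cell $I$, apart from moderately many points,
\begin{equation}\label{eq:margin}
|f_0(\theta)+F_1(Y\theta)\pm w(\theta)|\ge2h_I\qquad\text{for both signs.}
\end{equation}
Moreover $w(\theta/2)$ satisfies the hypotheses of Lemma~\ref{lem:signs} with $\mathfrak m_2=K^{-1/3}h^2$.
\end{claim}

\noindent\emph{Proof of claim.}
The functions $f_0$ and $F_1(Y\theta)$ are even. Translation by $1/2$ changes the sign of the first and preserves the second. So it is enough to define $w$ on $[0,1/4]$ and to prove \eqref{eq:margin} there for both $f_0$ and $-f_0$. Call a non-central cell \emph{special} if it is rough or $h_I>h$, and \emph{ordinary} otherwise.

On the ordinary cells, let $w=30h$ where $|U_*|<\sqrt D/K^2$, and $w=0$ elsewhere. By \eqref{eq:Phi} and Lemma~\ref{lem:spread}(a), $|f_0|\le41K^3h$ on these cells. So if $\dn{Y\theta}<K^{-13}$, then \eqref{eq:margin} follows from \eqref{eq:F1}. If $\dn{Y\theta}>K^{-13}$, then $F_1(Y\theta)=0$. By \eqref{eq:Phi}, either $w=0$ and $|f_0|\ge4h$, or $w=30h$ and $|f_0|\le21h$. Again \eqref{eq:margin} holds.

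On a special cell $I$, choose an algebraic polynomial $p_I$ with $|f_0-p_I|\le h_I$ on $I$. If $\eta_I\le1/(20D)$ we take $p_I=0$, using \eqref{eq:origin}. Otherwise we take a Taylor polynomial of degree $K^{15}$. This suffices because the degree of $f_0$ times the length of $I$ is $O(K^{14})$, and $\|f_0\|\le K^{O(1)}$. Consider the six functions
\[ \pm p_I(\theta)+\cV_1(Y\theta)+100K^3h\epsilon,\qquad\epsilon\in\{-1,0,1\}. \]
Let $w(\theta)$ be the least of the seven numbers $0,6h_I,\dots,36h_I$ that is at distance at least $3h_I$ from the moduli of all six. Then \eqref{eq:margin} holds. The cell splits into three intervals, on each of which $\cV_1(Y\theta)$ has the form $\alpha-\beta\log|\theta-\theta_0|$. By Rolle's theorem, on each such interval each of the six functions is either constant or takes every value at most $\deg p_I+1$ times. So $w$ has $O(1)$ steps in $I$ when $p_I=0$, and $O(K^{15})$ steps otherwise.

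For $\eta\ge\tau$ we have $\sum_{I:\,\eta_I\ge\eta}(P/\eta_I)^2\ll YP^2/\eta$. Together with Lemma~\ref{lem:spread}(a) and \eqref{eq:rough}, this gives
\[ \int_\T w^2\ll h^2/K+K^{-100}h^2+P^2/\tau\ll h^2/K . \]
The set $\{|U_*|<\sqrt D/K^2\}$ has $O(D)$ components. So $w$ has $O(D+K^{-100}Y)$ steps on the union of the ordinary cells. The sum of $w^2$ over all steps is therefore
\[ \ll h^2\big(D+K^{15}K^{-100}Y\big)+YP^2/\tau+K^{15}YP^2D\ll P^2K^{-1}h^4 . \]
As $P^2\le K^{1/10}$, both hypotheses of Lemma~\ref{lem:signs} hold. \hfill$\square$

\medskip
Let $F_2=\delta_2+\cV_2$ be the function obtained from $w(\theta/2)$ by Lemma~\ref{lem:signs}, and put
\[ F(\theta)=F_1(Y\theta)+F_2(2\theta). \]
Since $1/\mathfrak m_2<\tau$, the function $\cV_2(2\theta)$ vanishes off the central cells.

\medskip\noindent\emph{Rounding.}
Let $A'$ contain each $k\in\{1,\dots,T\}$ independently with probability $2(1-k/T)\widehat F(k)$. These are valid probabilities, they vanish for odd $k$, and their sum is $O(L^4\mathfrak m_2)$. The expectation of $f_{A'}$ is $F^\flat-\widehat F(0)$, where $F^\flat$ is the Fej\'er mean of $F$ of order $T$. By Lemma~\ref{lem:conc}, we can fix $A'$ with
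\[ \|f_{A'}-F^\flat\|\ll(L^5\mathfrak m_2)^{1/2}=L^{5/2}K^{-1/6}h=o(h). \]

Let $\mathcal B$ consist of the endpoints of the cells, the jumps of $F$, and the points excluded in Claim~\ref{claim:w}. This set has moderate size. Suppose that $\theta$ is at distance $r\ge1/T$ from $\mathcal B$. Then
\[ \int_{-u}^u|F(\theta+s)-F(\theta)|\,ds\le L^{O(1)}u^2/r\qquad(0<u\le1/2). \]
For $u\le r/2$ this holds because $F$ is $L^{O(1)}/r$-Lipschitz on the range of integration. For larger $u$ it holds because $|F(\theta)|$, and the mean of $|F|$ over any arc of length at least $1/T$, are moderate. The Fej\'er kernel is $O(\min(T,1/(Ts^2)))$, so summing over dyadic ranges of $s$ gives $|F^\flat(\theta)-F(\theta)|\le L^{O(1)}/(Tr)$. Hence $|f_{A'}-F|\le h$ outside the union $\mathcal E$ of suitable arcs of length $L^{O(1)}/T$ about the points of $\mathcal B$.

Let $A_2=A_0\cup A'$. The union is disjoint by parity, so $f_{A_2}=f_0+f_{A'}$. Let $\theta\notin\mathcal E$. If $\theta$ lies in a non-central cell $I$, then \eqref{eq:margin} gives $|f_{A_2}(\theta)|\ge h_I\ge P/\dn{2\theta}$. If $\theta$ lies in a central cell, then $\dn{2\theta}\le2\tau\le\min(1/P,1/(10D))$, and by \eqref{eq:origin},
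\[ |f_{A_2}(\theta)|\le|f_0(\theta)|+\cV_2(2\theta)+|F_1(Y\theta)|+h\le\frac2{\dn{2\theta}}+\frac2\tau\le\frac6{\dn{2\theta}}. \]
This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $T=\lfloor N/(\log N)^{C_0}\rfloor$, where the absolute constant $C_0$ is so large that the integer $q$ of Theorem~\ref{thm:near} satisfies $(q^2+1)T\le N$. Take $A_1$ from that theorem, and take $A_2$ and $\mathcal E$ from Theorem~\ref{thm:far} with $P=q^2$. Then $|A_1|+|A_2|\le N$.

Replace the part of $A_1$ in the class $1$ modulo $q$ by a progression $1,1+q,1+2q,\dots$, of such a length that $|A_1|+|A_2|=N$. A progression of difference $q$ contributes at most $1/(2\dn{q\theta})$ to a cosine sum. So the new set $A_1$ satisfies $\dn{q\theta}|f_{A_1}(\theta)|\le q$ everywhere, and $\dn{q\theta}|f_{A_1}(\theta)|\ge L^2-2$ in the range of Theorem~\ref{thm:near}.

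Now put
\[ A=\{2a:a\in A_1\}\cup\{qa:a\in A_2\}. \]
Since $q$ is odd and divides no element of $A_1$, the union is disjoint. Thus $|A|=N$, $\max A\le2qN$, and
\[ f_A(\theta)=f_{A_1}(2\theta)+f_{A_2}(q\theta). \]
Write $t=\dn{2q\theta}$, and suppose that $q\theta\notin\mathcal E$ and $t\ge q^2/T$. If the first alternative of Theorem~\ref{thm:far} holds at $q\theta$, then $t|f_A(\theta)|\ge q^2-q$. If the second holds, then $t\le q^{-2}$, and so $t|f_A(\theta)|\ge L^2-2-L$. In either case $|f_A(\theta)|\ge1$.

The remaining $\theta$ form a union of moderately many arcs, of total length at most $L^{O(1)}/T$. Let $[\theta_0,\theta_0+r]$ be a component of the closure of this union. By continuity $|f_A(\theta_0)|\ge1$. On the complex disc of radius $2r$ about $\theta_0$ we have $|f_A|\le N\exp(4\pi r\max A)$. By Jensen's formula, the number of zeros of $f_A$ within distance $r$ of $\theta_0$, counted with multiplicity, is $O(\log N+rqN)$. Summing over the components, the number of zeros of $f_A$ in a period is at most
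\[ L^{O(1)}\big(\log N+qN/T\big)=(\log N)^{O(1)}. \]
This proves Theorem~\ref{thm:main}. \qed

\end{document}
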